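\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hL}{\widehat\Lambda}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\lin}{span}

\title[Unimodular triangulations of dilations]{Unimodular triangulations of dilations\\ --- \\ an almost linear threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 52B20; Secondary 14M25}

\begin{document}

\begin{abstract}
Let $P$ be a lattice $d$-polytope of normalized volume at most $V\ge 2$. We prove that $cP$ has a regular unimodular triangulation for every integer $c\ge d\,(V\log 2d)^{C\log^4V}$, where $C$ is an absolute constant.

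This is an effective Knudsen--Mumford--Waterman theorem that covers all large dilations. The threshold is quasi-polynomial in the volume. For bounded volume it is optimal in the dimension up to a power of $\log d$.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Knudsen, Mumford and Waterman (KMW) \cite{KKMS}, some dilation of any lattice polytope has a regular unimodular triangulation. Haase, Paffenholz, Piechnik and Santos \cite{HPPS} found an explicit dilation factor, doubly exponential in both the dimension and the volume. Liu \cite{Liu} later showed that all sufficiently large dilations have unimodular triangulations, without giving a threshold. We prove a threshold that is almost linear in the dimension. All logarithms are in base two.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $\T$ be a lattice triangulation of a lattice $d$-polytope $P$ into simplices of volume at most $V$, where $V\ge2$. Then $c\T$ has a unimodular regular refinement for every integer
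\[
c\ \ge\ d\,(V\log 2d)^{C\log^4V}.
\]
In particular, if $\vol(P)\le V$, then $cP$ has a regular unimodular triangulation for all these $c$.
\end{theorem}

The number of simplices in $\T$ plays no role. For every $\varepsilon>0$ the threshold is at most $d^{1+\varepsilon}\,2^{C_\varepsilon\log^5V}$. The exponent of $d$ cannot be lowered below one, since there are $d$-simplices of volume two that need $c\ge d/2$ \cite[Example~1.2]{SZ}.

If one dilation is enough, the first half of the proof already gives a short explicit formula.

\begin{theorem}\label{thm:explicit}
Let $\T$ be as above and $K\ge 2(d+1)V^2$ an integer. Then $K^{\lceil 10\log^2V\rceil}\,\T$ has a unimodular regular refinement.
\end{theorem}

\subsection{What?}
Volumes are normalized, so \emph{unimodular} simplices are those of volume one. A refinement of a polyhedral complex or fan is a \emph{regular refinement} if there is a continuous function that is convex and piecewise linear on each old cell, with the new cells as its domains of linearity in that cell. A triangulation of $P$ is \emph{regular} if it is a regular refinement of $P$ itself.

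We use the following standard facts \cite{DRS,KKMS}. Stellar subdivisions and pulling refinements are regular refinements. Regular refinements can be composed, and restricted to subspaces. Every lattice polytope has a regular lattice triangulation. Hence the last sentence of Theorem~\ref{thm:main} follows from the rest.

\subsection{Why? Who?}
The KMW theorem is the combinatorial part of semistable reduction. The dilation factor is the degree of a base change, and regularity corresponds to projectivity. See \cite{ALT} for the version over higher-dimensional bases.

Weaker properties are known to appear early: $cP$ is integrally closed for $c\ge d-1$ \cite{BGT}, and is covered by unimodular simplices once $c$ exceeds a polynomial in $d$ \cite[Theorem~3.23]{BG}. In dimension three, unimodular triangulations (not necessarily regular) exist for $c=4$ \cite{KS} and for $c\ge6$ \cite{SZ}. In general dimension the factor in \cite{HPPS} is
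\[
(d+1)!^{\,\vol(P)!\,(d+1)^{(d+1)^2\vol(P)}} .
\]
Its authors ask for a singly exponential bound, and suggest that about $d^V$ should suffice. Both of our theorems give bounds below $d^{O(V)}$. Liu remarks that the triangulations in \cite{Liu} can be made regular, and that the resulting threshold should be doubly exponential.

For cones, the analogous problem is to find a unimodular triangulation by short vectors. Bruns and von Thaden \cite{BvT} obtain length $d^2V^{O(\log V)}$, and von Thaden \cite{vT} obtains $V^{O(d)}$. These bounds do not carry over to polytopes, where all vectors must have the same height.

\subsection{What is new?}
Several ingredients come from earlier work. Box points go back to Waterman \cite{KKMS}. Concentric copies of a simplex, and minimal faces with disjoint stars, are used in \cite{HPPS}. The idea of enlarging the coordinates of a box point so that they have small prime factors, and of measuring progress by an additive arithmetic function, is from \cite{BvT}. Reaching all large dilations through two coprime ones is Liu's idea.

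We add two constructions. The first is a sequence of stellar subdivisions that improves all simplices of a triangulation at once, for any dilation factor above a polynomial bound and with no divisibility condition (Section~\ref{sec:round}). Iterating it costs a factor $d$ each time. To pay that factor only once, we triangulate the cone over $P$ into unbounded cells with few vertices, and cut it at height $c$ at the very end. This needs the second construction, which closes off a non-unimodular cone exactly at a prescribed height (Section~\ref{sec:tips}).

\subsection{What is left?}
Theorem~\ref{thm:main} falls short of the following statement, which we cannot prove or disprove.

\begin{question}
Does Theorem~\ref{thm:main} hold for all $c\ge d\,V^{C}$?
\end{question}

Our power of $\log d$ comes from a single place, where a set of vertices is split into parts whose sizes are powers of two. We do not claim that the dependence on $V$ is optimal, and we do not address flagness.

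\section{Methods}

\subsection{Points and directions}
Let $\Lambda$ be a lattice and $\hL=\Z\oplus\Lambda$. The first coordinate of a vector is its \emph{degree}. Lattice vectors of degree one are \emph{points}, and nonzero lattice vectors of degree zero are \emph{directions}.

A \emph{complex} $X$ is a finite simplicial fan with full-dimensional convex support, together with a generator for each ray that is a point or a direction. We identify its cones, of any dimension, with their sets of generators and call them \emph{cells}. In degree one, a cell is the Minkowski sum of a lattice simplex and a simplicial cone. A lattice triangulation is a complex without directions. The dilation $KX$ replaces every point $(1,y)$ by $(1,Ky)$. Our refinements never add directions.

The \emph{group} of a cell $\tau$ is $G(\tau)=(\hL\cap\lin\tau)/\Z\tau$, and $\vol(\tau)$ is its order. Coordinates in the basis $\tau$ embed $G(\tau)$ in $(\R/\Z)^\tau$. For $S\subset\tau$, the group $G(S)$ consists of the elements that vanish outside $S$. The \emph{core} of $\tau$ is the smallest $S$ with $G(S)=G(\tau)$. Proper faces of the core have at most half its volume.

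A cell is \emph{pure} if all elements of its group vanish at its points, and \emph{free} if they all vanish at its directions. Both properties pass to faces.

\subsection{Stellar subdivisions and pushing}
Let $S$ be a cell and $x=\sum_{u\in S}\lambda_uu$ a point with all $\lambda_u>0$. The stellar subdivision at $x$ replaces each $\tau\supset S$ by the cells $(\tau\setminus u)\cup x$ for $u\in S$, which have volume $\lambda_u\vol(\tau)$. We call it \emph{unimodular} if all $\lambda_u=1$. If $\tau'$ is any cell obtained from $\tau$ by unimodular subdivisions, then $\Z\tau'=\Z\tau\cap\lin\tau'$. So $G(\tau')$ embeds in $G(\tau)$.

Let $s\colon\hL\to\Z$ be linear and equal to $0$ or $-1$ on each direction. A cell is \emph{$s$-active} if it has a point with $s>0$.

\begin{lemma}\label{lem:push}
Suppose that $s$ takes both signs on $X$ and that no $s$-active cell has a point with $s<0$. After finitely many unimodular subdivisions of edges $\{y,v\}$, where $y$ is a point with $s(y)>0$ and $v$ is a direction with $s(v)=-1$, the section $\{s=0\}$ is a subcomplex. Each of its maximal cells is a facet of an $s$-active cell.
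\end{lemma}

\begin{proof}
Always subdivide an edge of this kind with $s(y)$ maximal. This destroys the edge, and all new edges contain the point $y+v$, on which $s$ is smaller and nonnegative. So the process stops. At the end $s$ does not change sign on any cell, and the claims follow.
\end{proof}

We call this process \emph{pushing}.

\subsection{Refining a dilation}\label{sec:lift}
The \emph{lift} of $X$ is the complex in $\Z\oplus\hL$ whose only point is $O=(1,0)$ and whose maximal cells are the $O\cup\tau$, for $\tau$ maximal in $X$. Thus all generators of $X$ are directions of the lift. For $K\ge1$ put $\sigma(k,p)=Kk-\deg p$. This equals $-1$ on the points of $X$ and $0$ on its directions. The map $(k,(Kk,y))\mapsto(k,y)$ identifies the lattice $\ker\sigma$ with $\hL$, and the section of the lift with $KX$.

So we get a regular refinement of $KX$ as follows: subdivide the lift stellarly at some points $O+p$ with $\deg p\le K$, push with respect to $\sigma$, and take the section. We write a point $O+p$ of the result simply as $p$. It is a vector of degree $K$ in the support of $X$.

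\subsection{An additive function}
Let $\psi$ be the homomorphism from the positive rationals to $(\R,+)$ with $\psi(p)=2\log^2p$ for all primes $p$. For integers $m\ge1$ we have $0\le\psi(m)\le2\log^2m$, and $\psi(m)=0$ only for $m=1$.

\begin{lemma}\label{lem:arith}
Let $p$ be a prime. Every nonzero residue modulo $p$ has a representative $0<z\le p^2/2$ with $\psi(z/p)\le-1$ and with no prime factor above $p$. Moreover, $z=\lfloor p/2\rfloor$ and $z=\lceil p/2\rceil$ have these properties.
\end{lemma}

\begin{proof}
If $z\le2p/3$, then $\psi(z)\le2(\log p-\frac12)^2\le\psi(p)-1$. This settles the last claim and the residues up to $p/2$. Any other residue is $-2^eu$ with $u$ odd and $2^eu<p/2$, and then $p\ge3$. Take $z=2^{e+1}\cdot\frac{p-u}2$. Since $e+1\le\log p$,
\[
\psi(z)\le2\log p+2(\log p-1)^2=\psi(p)-2\log p+2\le\psi(p)-1.\qedhere
\]
\end{proof}

\section{Dilations and the KMW theorem}

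Fix $V\ge2$ and put $\rho=\lceil10\log^2V\rceil$.

\subsection{Improving all cells in one dilation}\label{sec:round}
We allow some points of a complex $X$ to be declared \emph{frozen}. The \emph{cap} of a cell consists of its frozen points and its directions. Define
\[
\Phi(\tau)=\psi\Big(\frac{\vol\tau}{\vol\cp\tau}\Big)+10\log^2\vol\cp\tau\ \ge\ 0 .
\]
Cells of volume at most $V$ have $\Phi\le\rho$. If the volume of a cell is multiplied by $\lambda$, and that of its cap is divided by an integer $m$, then $\Phi$ changes by at most
\begin{equation}\label{eq:change}
\psi(\lambda)+\psi(m)-10\log^2m\ \le\ \psi(\lambda)-8\log^2m .
\end{equation}
Passing to a face $S\subset\tau$ does not increase $\Phi$, because $G(S)/G(\cp S)$ embeds in $G(\tau)/G(\cp\tau)$. Call $X$ \emph{admissible} if all caps have volume at most $V$ and no prime above $V^2$ divides the volume of a cell.

Let $X$ be admissible and $G(\tau)\ne G(\cp\tau)$. Choose $g\in G(\tau)$ whose order is a power of a prime $p$, with $g\notin G(\cp\tau)$ and $pg\in G(\cp\tau)$. Let $S$ be its support. Choose any unfrozen point $y\in S$, the \emph{pivot}. Replacing $g$ by a multiple prime to $p$, we may assume $g_y=\lfloor p/2\rfloor/p$. Represent $g$ by $x=\sum_{u\in S}\lambda_uu$, where:
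\begin{itemize}
\item $\lambda_y=\lfloor p/2\rfloor/p$, so that $\lambda_y\ge\frac13$;
\item for other $u$ with $g_u$ of order $p$, $\lambda_u=z/p$ with $z$ from Lemma~\ref{lem:arith};
\item if $g_u$ has order $p^{e+1}$ with $e\ge1$, then $0<\lambda_u<1$.
\end{itemize}
We call $x$ a \emph{reducer}. In the last case $u$ lies in the cap and $p^e\le V$, so the numerator of $\lambda_u$ is below $p^{2e}\le V^2$. In all cases $\lambda_u\le V^2$.

\begin{lemma}\label{lem:round}
Let $X$ be admissible, with at most $t$ points in each cell, and let $K\ge2tV^2$. Choose a reducer in every maximal cell $\tau$ with $G(\tau)\ne G(\cp\tau)$. Then $KX$ has an admissible regular refinement $X'$, whose frozen points are those lying in dilated caps, such that:
\begin{enumerate}
\item If a maximal cell $\tau'$ lies in $K\tau$ and has $j$ fewer directions than $\tau$, then $\Phi(\tau')\le\Phi(\tau)-j$. If $G(\tau)\ne G(\cp\tau)$, then $\Phi(\tau')\le\Phi(\tau)-1$.
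\item Every point of $X'$ is a sum of points of one cell of $X$ and at most two copies of a reducer supported in that cell.
\item If a cell $S$ supports no reducer (for instance, if it is a cap), then the groups of all cells of $X'$ in $KS$ embed in $G(S)$. If $S$ is pure, so are these cells.
\end{enumerate}
\end{lemma}

We call the passage from $X$ to $X'$ a \emph{round}.

\begin{proof}
We work in the lift. There, the cap of a cell means the set of its generators that lie in a cone spanned by $O$ and a cap of $X$. Thus $\Phi(O\cup\tau)=\Phi(\tau)$.

Go through the chosen reducers in any order. Let $x$ have support $S$ and pivot $y$, and skip it if $O\cup S$ is no longer a cell. Otherwise put $r=K-2\deg x\ge0$ and subdivide stellarly, in this order, at
\[
p_i=O+x+iy\quad(0\le i\le r),\qquad q_i=p_i+x\quad(0\le i\le r).
\]
The subdivisions at $p_1,\dots,p_r$ are unimodular subdivisions of edges. The point $q_r$ subdivides the cell $p_r\cup S$. For $i<r$, the point
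\[
q_i=(1-\lambda_y)p_i+\lambda_yp_{i+1}+\sum_{u\in S\setminus y}\lambda_uu
\]
subdivides the cell $\{p_i,p_{i+1}\}\cup(S\setminus y)$. After the last reducer, push and take the section. This defines $X'$, and (2) is clear.

If $S$ supports no reducer, then $O\cup S$ is affected only by pushing. Pushing is unimodular and never removes a direction of $X$ from a cell. This proves (3). It also shows that in each single subdivision the volume of the new cap divides that of the old one. The volume of the cell is multiplied by $1$, by $1-\lambda_y$, or by some $\lambda_u$. Hence $X'$ is admissible.

We now follow $\Phi$ using \eqref{eq:change}. A factor $1$ does not increase it. A factor $1-\lambda_y$, or $\lambda_u$ with $g_u$ of order $p$, decreases it by at least one, by Lemma~\ref{lem:arith}. Suppose that $g_u$ has order $p^{e+1}$ with $e\ge1$. The group of the old cap contains $pg$, whose $u$-coordinate has order $p^e$, and the new cap lacks $u$. So $m\ge p^e$ in \eqref{eq:change}, while
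\[
\psi(\lambda_u)\le2\log^2(p^{2e})-2\le8\log^2m-2 .
\]
So $\Phi$ drops by at least one in every step with factor $1-\lambda_y$ or $\lambda_u$. Directions of $X$ are lost only in these steps.

Finally let $G(\tau)\ne G(\cp\tau)$. Then $O\cup\tau$ is subdivided when some reducer is processed. After the first such reducer, the only maximal cell in it that has not undergone one of these steps is $q_r\cup\tau$. This cell is not $\sigma$-active, as $\sigma(q_r)=0$. Maximal cells of $X'$ are facets of $\sigma$-active cells, so (1) follows.
\end{proof}

\begin{corollary}\label{cor:pure}
Let $X$ be admissible, without frozen points, with $\Phi\le\rho$ and at most $t-\rho$ points in each cell. After $\rho$ rounds with $K\ge2tV^2$, all cells are pure.
\end{corollary}

\begin{proof}
By (1), the number of points in a cell stays at most $t$. Pure cells have only pure descendants, and on all other maximal cells $\Phi$ drops by at least one in each round. A cell with $\Phi=0$ is pure.
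\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Without directions, pure means unimodular and all cells have at most $d+1$ points. So the previous argument applies with $t=d+1$.
\end{proof}

\subsection{Shells of every large height}\label{sec:shells}
From now on the directions are the vectors $(v,1)\in\Lambda=\Z^{d+1}$, for $v$ a vertex of $\T$. The last coordinate is the \emph{height}. Given an integer $c$, the \emph{top}, the \emph{size} of $(k,y)\in\hL$ is
\[
s(k,y)=ck-\operatorname{height}(y).
\]
Directions have size $-1$, and \emph{active} will mean $s$-active. When we dilate by $K$ we multiply the top by $K$. The size of a new point $p$ is then $s(p)$, computed with the old top in the notation of Section~\ref{sec:lift}. We fix the constants
\begin{gather*}
n=d+1,\qquad L=\lceil\log V\rceil,\qquad t=(L+2)\big(\rho+3+V\lceil\log2n\rceil\big),\\
K=2tV^2,\qquad J=(L+2)(\rho+1),\qquad Q=12V^2(4K+4)^J .
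\end{gather*}
Suppose the pivot of a reducer $x$ has size at least $T\ge12nV^2$, and its other points have nonnegative size. Then
\begin{equation}\label{eq:size}
s(x)\ \ge\ T/3-nV^2\ \ge\ T/4 .
\end{equation}

Let $F$ be the set of directions given by a simplex of $\T$, and let $o=(1,0)$. In this section and the next we work in the span of $o\cup F$. A \emph{filling} of $F$ is a complex that regularly refines the cell $o\cup F$, and in which all points other than $o$ have all their $F$-coordinates positive. So no proper face of $o\cup F$ is subdivided. Exactly one maximal cell contains $F$, and we call its point the \emph{summit}.

The degree of a reducer is an integer, so its support has at least two points. Hence a round turns a filling into a filling and dilates the summit.

\begin{proposition}\label{prop:shell}
For every integer $H\ge nQ$, there is a filling of $F$ whose cells are all pure, whose summit has height $H$, and whose points have height at most $H+nQ$.
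\end{proposition}

\begin{proof}
Let $a\ge n$. Subdivide at $o+\sum_{v\in F}v$. Then keep adding one fixed $v\in F$ to the summit, by unimodular subdivisions, until it has height $a$. In this filling all cells have volume at most $V$ and at most three points.

Take the top $a+4^\rho\cdot12nV^2$ and apply Corollary~\ref{cor:pure}. By Lemma~\ref{lem:round}(2) and \eqref{eq:size}, all sizes stay positive. With $M=K^\rho$ we get a filling with pure cells, summit at height $Ma$, and all points at height at most $Ma+nQ$. The same works for $M'=(K+1)^\rho$.

The numbers $M$ and $M'$ are coprime, and $H\ge n(M+M')+MM'$. So $H=Ma+M'a'$ with $a,a'\ge n$. Insert a translate of the filling for $M'a'$ into the summit cell of the filling for $Ma$.
\end{proof}

\subsection{Closing off a cone}\label{sec:tips}
A shell only moves the cone on $F$ upwards, and some of its points may be higher than the summit. The next filling has its summit exactly at the top, and no active cell has a point above it.

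\begin{proposition}\label{prop:tip}
For every integer $\Theta\ge n$ there are a top $c_F$, with $\Theta\le c_F\le Q\Theta$, and a filling of $F$ such that:
\begin{enumerate}
\item The summit has size zero.
\item Active cells are pure and have no points of negative size.
\item In an active cell that is not unimodular, every point has size zero or at least $\Theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the cell $o\cup F$ and the top $4^J\cdot12V^2\Theta$. Points will be labelled \emph{deep} or \emph{shallow}, and $o$ is deep. We perform at most $J$ operations, each a round or one of Steps 1 and 3 below. Each multiplies the top by at most $K$, and divides our lower bound for the sizes of deep points by at most four. So the final top is in the stated range, and deep points always have size at least $12V^2\Theta$.

Until Step 4, the frozen points are the shallow ones, and they have nonnegative size. Call a cap \emph{bad} if it is neither free nor pure. We will establish the following for $N=V,V/2,\dots,V/2^L$.
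\begin{quote}
$(*_N)$ The filling is admissible and $\Phi\le\rho$. If the cap of an active cell is not free, its points have size zero. If it is bad, its volume is at most $N$.
\end{quote}
We check at the end that cells never have more than $t$ points.

\smallskip\noindent\emph{Merging.}
Steps 1 and 3 use the following construction. It takes place inside a cell $\tau$ of an earlier complex, or inside its dilation. Write $\xi_u$ for the coordinates in the basis $\tau$. The situation will be this:
\begin{itemize}
\item $G(\tau)$ has order at most $V$. Its elements vanish at the deep points of $\tau$, and at all directions outside a nonempty set $E$.
\item For each deep $y\in\tau$ there is a point $y^*$ with integer coordinates. It has $\xi_y=1$, and $\xi_u=0$ if $u$ is another deep point or a direction outside $E$.
\item All shallow points present are sums of shallow points of $\tau$, and have size zero. We call them \emph{old}.
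\end{itemize}
Sort $E$ into at most $V$ classes, according to the character of $G(\tau)$ that each coordinate defines. Using binary expansion, split each class into at most $\log2n$ \emph{pieces} whose cardinalities are powers of two.

First we \emph{round off}. Fix $v_0\in E$. By unimodular subdivisions, add $v_0$ to each $y^*$ repeatedly (fewer than $n$ times), until we reach a point $y^{**}$ whose size is divisible by the cardinality of every piece. The points $y^{**}$, and all points created from now on, are called \emph{inner} and are declared shallow.

Now take the pieces $B$ in order of decreasing cardinality. As long as there is a cell $z\cup B$ with $z$ inner of positive size, choose one with $s(z)$ maximal and subdivide at $z+\sum_{v\in B}v$. While $B$ is treated, the sizes of inner points are multiples of $|B|$, so they stay nonnegative. The process stops as in Lemma~\ref{lem:push}. Later subdivisions only affect cells with an inner point of positive size. So in the end no such cell contains a whole piece. We claim:
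\begin{equation}\label{eq:free}
\text{a cap with an inner point of positive size is free.}
\end{equation}
Let $w=\sum\mu_zz+\sum\alpha_vv$ be a lattice vector in its span, with $\alpha_v=0$ for directions not in the cap. Each inner point is some $y^{**}$ plus a vector that is constant on each piece. Hence, for $v$ in a piece $B$,
\[
\xi_v(w)=\alpha_v+\sum_{y\text{ deep}}\xi_v(y^{**})\,\xi_y(w)+\gamma_B ,
\]
with $\gamma_B$ independent of $v$. The sum is an integer, and $\xi_v(w)$ is constant modulo $\Z$ on $B$. So $\alpha_v$ is constant modulo $\Z$ on $B$. Some $v\in B$ is missing from the cap, so these $\alpha_v$ are integers. For $v\notin E$ we have $\alpha_v=\xi_v(w)\in\Z$. This proves \eqref{eq:free}.

\smallskip\noindent\emph{Step 1: the start.}
Subdivide at $o^*=o+\sum_{v\in F}v$, and merge with $\tau=o\cup F$ and $E=F$. All subdivisions are unimodular, so \eqref{eq:free} gives $(*_V)$. The summit is inner and its cell contains all pieces, so it has size zero. This remains true from now on.

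\smallskip
Steps 2 and 3 lead from $(*_N)$ to $(*_{N/2})$. We perform them $L$ times.

\smallskip\noindent\emph{Step 2: isolating the largest bad caps.}
Perform $\rho$ rounds. The new frozen points are shallow and the others deep. Pivots are deep, so \eqref{eq:size} controls the sizes of deep points.

New shallow points are sums of old ones. So on the span of a new cap, the coordinates at the directions are the same linear functions as before, and free caps have free descendants. Pure caps have pure descendants by Lemma~\ref{lem:round}(3). Therefore $(*_N)$ is preserved.

Consider now an active maximal cell $\tau$ whose cap is bad and has volume above $N/2$. All its ancestors have bad caps, of volume at most $N$ and divisible by $\vol\cp\tau$. So these volumes are equal, and the second term of $\Phi$ has been constant. Lemma~\ref{lem:round}(1) then forces the first term to be zero. That is, $G(\tau)=G(\cp\tau)$.

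Call these cells \emph{critical}. The core of a critical cell is $S=\beta\cup E$, where $\beta$ is a set of points of size zero and $E$ is a set of directions. Both are nonempty. Any active maximal cell containing $S$ has a bad cap, whose volume is at most $N$ and a multiple of $\vol S$. So it is critical too, with the same core.

\smallskip\noindent\emph{Step 3: removing them.}
Pass to the lift. For each such core $S$ and each deep $y$ for which $S\cup y$ is a cell, subdivide at
\[
O+y+\sum_{u\in S}u .
\]
Then keep adding one fixed element of $\beta$, by unimodular subdivisions, until we reach a point $O+y^*$ with $\deg y^*=K$. When this is done, push and take the section. Finally, for each $S$, merge using its set $E$ and its points $y^*$.

The point $y^*$ has positive coordinates on all of $S\cup y$. So merging affects only critical cells with core $S$, and it uses the same pieces in all of them. All subdivisions are unimodular, and our bound on the sizes of deep points drops by at most $2n$. Non-critical cells are only pushed, so their descendants satisfy $(*_{N/2})$ as in Step 2.

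Let $\tau$ be critical. The groups of all new cells in $K\tau$ embed in $G(S)$, via the coordinates $\xi_u$ modulo $\Z$. By \eqref{eq:free}, it remains to consider an active cell $\tau'$ whose shallow points all have size zero, and to show that $G(\cp\tau')$ is a proper subgroup of $G(S)$.

Let $\tau_1$ be a maximal cell containing $\tau'$, in the complex we had just after rounding off. We claim that one of the following holds:
\begin{itemize}
\item[(a)] some $u\in E$ is missing from $\tau_1$;
\item[(b)] for some $u\in\beta$, all old shallow points of $\tau_1$ have $\xi_u=0$;
\item[(c)] each point of $\tau_1$ is an old shallow point or some $y^{**}$.
\end{itemize}
To see this, look at the lifted cell from which $\tau_1$ descends, just before pushing. If it lacks an element of $E$, we get (a). If it lacks $O$ or an element of $\beta$, we get (b). Otherwise it consists of $O$, of elements of $\cp\tau$, and of points $O+y^*$. Pushing then creates only shallow points in it. After rounding off, $\tau_1$ either lacks $v_0$, or has each $y^*$ replaced by $y^{**}$. This gives (a) or (c).

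Case (c) is impossible, since $\tau'$ has a deep point. In cases (a) and (b), all inner points of $\tau'$ that come from $y^{**}$ have the same $u$-coordinate as $y^{**}$. So $\cp\tau'$ lies in the hyperplane
\[
\xi_u=\sum_{y\text{ deep}}\xi_u(y^{**})\,\xi_y .
\]
The right side is an integer on lattice vectors. Hence $G(\cp\tau')$ embeds in $G(S\setminus u)$, which is a proper subgroup because $S$ is a core. This proves $(*_{N/2})$.

\smallskip\noindent\emph{Step 4: the end.}
No active cell has a bad cap now. So the \emph{shallow part} of each active cell, meaning its shallow points and its directions, is either free, or pure with all points of size zero.

Unfreeze all points. By \eqref{eq:change} this does not increase $\Phi$. Apply Corollary~\ref{cor:pure}, choosing a deep pivot whenever the support of a reducer contains a deep point. In each round, call a new point shallow if it lies in a dilated shallow part, and deep otherwise.

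Consider an active cell. A reducer supported in its shallow part can exist only if that part is free. It then involves no directions, and has nonnegative size. So the new shallow points in this cell are nonnegative combinations of old shallow points, and the dichotomy above persists as in Step 2. All other reducers in the cell satisfy \eqref{eq:size}, which controls the new deep points. Cells that are not active have no active descendants.

At the end all cells are pure, and we have (2). If an active pure cell is not unimodular, its shallow part is not free, which gives (3).

\smallskip\noindent\emph{Counting points.}
The number of points of a maximal cell is one more than the number of directions it has lost. A run of $\rho$ rounds loses at most $\rho$ directions. Steps 1 and 3 lose at most one before merging, one in rounding off, and one for each piece. So cells have at most $1+(L+1)(\rho+2+V\log2n)\le t-\rho$ points before Step 4, as required.
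\end{proof}

\subsection{Proof of the main theorem}
Put $T_i=n(3Q^2)^{L-i}$. We have $K\le(V\log2d)^{O(1)}$ and $JL=O(\log^4V)$, so
\[
T_0\le d\,(V\log2d)^{O(\log^4V)} .
\]
Fix a top $c\ge T_0$. Let $X_0$ be the complex with maximal cells $o\cup F$, for $F$ a $d$-simplex of $\T$. Its section $\{s=0\}$ is $c\T$. For $0\le i\le L$ we construct a regular refinement $X_i$ of $X_0$ with this property:
\begin{quote}
Each active cell is pure and has no point of negative size. If it is not unimodular, its volume is at most $V/2^i$ and each of its points has size zero or at least $T_i$.
\end{quote}
The complex $X_0$ has it. Given $X_i$, consider the cores $F$ of its non-unimodular active cells of volume above $V/2^{i+1}$. They consist of directions. An active cell $\tau\supset F$ has volume divisible by $\vol F$ and smaller than $2\vol F$. Therefore
\begin{equation}\label{eq:split}
\hL\cap\lin\tau=(\hL\cap\lin F)\oplus\Z(\tau\setminus F).
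\end{equation}
In particular no active cell contains two of these cores, and we can treat them one at a time. Fix $F$, and take $c_F$ and a filling from Proposition~\ref{prop:tip} with $\Theta=T_{i+1}+nQ$. Then $c_F+nQ\le T_i$.

\smallskip\noindent\emph{Making the sizes equal.}
Take in turn each point $y$ of $X_i$ of positive size for which $y\cup F$ is a cell. Replace this cell by a translate of the filling of Proposition~\ref{prop:shell} with $H=s(y)-c_F$, and extend to the cells containing it by joins. This is a regular refinement: normalize the convex function of the filling to vanish on the boundary, and give value zero to all other generators.

By \eqref{eq:split}, each new cell has the same group as its part in the filling, so it is pure. New points have size at least $c_F-nQ\ge T_{i+1}$. New cells that do not contain $F$ have volume at most $\vol(F)/2$. In the active cells that contain $F$, equation \eqref{eq:split} still holds, and all points now have size $0$ or $c_F$.

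\smallskip\noindent\emph{Closing off.}
Let $\tau\supset F$ be active, and let $Y$ be its set of points of size $c_F$. Let $\pi$ be the linear map on $\lin\tau$ that sends $Y$ to $o$, fixes $F$, and kills the other generators. Subdivide $\tau$ by the preimages of the cells of the filling from Proposition~\ref{prop:tip}. The normalized convex function of that filling pulls back compatibly. It vanishes on each face that misses $Y$ or an element of $F$. So, extended by zero, it shows that we have a regular refinement of the whole complex.

Let $\kappa$ be a maximal cell of the filling, with points $o+p_1,\dots,o+p_m$. Its preimage is generated by the points $y+p_j$ for $y\in Y$, by the directions of $\kappa$, and by $\tau\setminus(Y\cup F)$. The points $y+p_j$ form a product of two simplices, and the other generators are linearly independent modulo their span.

Triangulate all these cones by pulling their generators. Every maximal simplex on the vertices of a product of two simplices generates the same lattice as all the vertices \cite[Section~6.2]{DRS}. So, by \eqref{eq:split}, each new maximal cell over $\kappa$ has volume $\vol\kappa$. It contains the directions of $\kappa$, so it is pure if $\kappa$ is.

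The size of $y+p_j$ equals that of $o+p_j$ with respect to the top $c_F$. So if the new cell is active, then $\kappa$ is active. In that case $\kappa$ is pure and does not contain $F$, whence $\vol\kappa\le\vol(F)/2$. Proposition~\ref{prop:tip} also gives the conditions on sizes. Doing this for all cores produces $X_{i+1}$.

\smallskip
In $X_L$ all active cells are unimodular. Push with respect to $s$. By Lemma~\ref{lem:push}, the section $\{s=0\}$ consists of faces of unimodular cells. It is a unimodular regular refinement of $c\T$, and Theorem~\ref{thm:main} is proved.\qed

\end{document}
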